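\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bdry}{\partial_\infty}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\Cdim}{Cdim}

\begin{document}

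\title[Optimal metrics need not be visual]{Optimal metrics on boundaries of hyperbolic groups need not be visual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{Kin15}, K. Kinneberg used a discrete length-volume inequality and a conformal elevator to prove a de-snowflaking theorem for group actions on fractal spheres. Carrying this method over to the boundary of a hyperbolic building, we disprove the strong form of a conjecture of B. Kleiner. Namely, we construct a hyperbolic group whose boundary attains its Ahlfors regular conformal dimension, although no visual metric coming from a geometric action of the group attains it. The same group has no geometric action of extremal entropy in the coarse geometric setting.
\end{abstract}


\maketitle

\section{Introduction} \label{intro}

Let $G$ be a non-elementary hyperbolic group. Each geometric action of $G$ on a proper geodesic space equips the boundary $\bdry G$ with a family of visual metrics. These metrics depend on the action, but all of them are Ahlfors regular and any two are quasisymmetrically equivalent. The metrics in this quasisymmetry class form the \textit{conformal gauge} of $G$. The \textit{(Ahlfors regular) conformal dimension} $\Cdim \bdry G$, which goes back to P. Pansu \cite{Pan89}, is the infimum of the dimensions of the Ahlfors regular metrics in the gauge. When such a metric realizes the infimum, we call it \textit{optimal} and say that the conformal dimension is \textit{attained}.

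The gauge is much larger than the collection of visual metrics, and a typical member has little to do with the group. If an optimal metric exists, can one always be found that comes from an action of $G$?

\subsection{Attaining the conformal dimension}

The classical examples suggest so. For a uniform lattice acting on a rank-one symmetric space, Pansu \cite{Pan89} showed that the natural visual metric is optimal. For Fuchsian buildings in which the thickness of a wall depends only on its type, M. Bourdon \cite{Bou97, Bou00} found an optimal metric, and it is visual for a weighted gallery distance. There are also general situations in which attainment produces an action.

\begin{theorem}[Bonk--Kleiner \cite{BK02, BK05}] \label{BK}
Suppose that $Q = \Cdim \bdry G$ is attained. If $Q>1$, then every optimal metric is $Q$-Loewner. If $Q \geq 1$ is the topological dimension of $\bdry G$, or if $\bdry G$ is homeomorphic to $\Sp^2$, then $G$ acts geometrically on a real hyperbolic space.
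\end{theorem}

In the last two cases the round metric on the sphere is both optimal and visual. The problem list compiled by M. Kapovich after the 2005 AIM workshop on boundaries records the following prediction.

\begin{conj}[Kleiner, see \cite{Kap}] \label{conj}
Let $G$ be a hyperbolic group.
\begin{enumerate}
\item[\textup{(a)}] $\Cdim \bdry G$ is the infimum of the Hausdorff dimensions of visual metrics, taken over all geometric actions of $G$.
\item[\textup{(b)}] If $\Cdim \bdry G$ is attained, then it is attained by a visual metric.
\end{enumerate}
\end{conj}

Part (b), the bolder of the two assertions, is our subject; we make no claim about part (a). It is a different statement from Kleiner's conjecture on the combinatorial Loewner property, for which see \cite{AER26}. One may view (b) as a version, for general boundaries, of the Sullivan--Tukia theorem \cite{Tuk86}, which replaces a quasiconformal structure preserved by a group with a conformal one.

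\subsection{A counterexample}

The action of $G$ on a visual metric is \textit{strongly quasi-M\"obius}: cross-ratios are distorted by at most a fixed factor. Our main result shows that even this weak remnant of visuality can be incompatible with optimality.

\begin{theorem} \label{mainthm}
There are a torsion-free hyperbolic group $G$, acting geometrically on a two-dimensional $\CAT(-1)$ complex, and a number $3/2<Q<2$ with the following properties.
\begin{enumerate}
\item[\textup{(i)}] $\Cdim \bdry G = Q$, and this value is attained by a metric $d_{new}$.
\item[\textup{(ii)}] The action of $G$ is not strongly quasi-M\"obius with respect to any optimal metric. In particular, every visual metric, for every geometric action of $G$, has Hausdorff dimension strictly larger than $Q$.
\item[\textup{(iii)}] The Hausdorff $Q$-measure of $d_{new}$ is singular with respect to the Patterson--Sullivan measure of every geometric action of $G$.
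\end{enumerate}
Thus Conjecture \ref{conj}\textup{(b)} is false.
\end{theorem}

\begin{remark}
The example is explicit. The group is the fundamental group of a complex made of $36$ right-angled hexagons, and $Q$ is determined by a finite system of equations (Lemma \ref{balance}). The universal cover is a right-angled hyperbolic building, but walls of the same type can have different thicknesses. By Theorem \ref{BK}, its boundary is a Loewner space.
\end{remark}

There is a companion statement about entropy. Recall that the condition $\AC_u(-1)$ of M. Bonk and T. Foertsch \cite{BF06} is a coarse substitute for $\CAT(-1)$, and let $e(G)$ denote the exponential growth rate of an orbit. For groups with boundary $\Sp^n$, $n \geq 2$, Kinneberg \cite[Theorem 1.8]{Kin15} proved that $e(G) \geq n$ for geometric actions on such spaces and that equality characterizes $\Hy^{n+1}$ up to rough isometry. For our group the natural lower bound is $Q$, and there is no extremal action.

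\begin{theorem} \label{entropy}
Let $G$ and $Q$ be as in Theorem \ref{mainthm}. Every geometric action of $G$ on a proper, geodesic $\AC_u(-1)$-space has $e(G) > Q$.
\end{theorem}

\subsection{Length, volume, and reversibility}

Our strategy comes from the de-snowflaking theorem in \cite[Section 4]{Kin15}. There, an open cover of an $n$-cube is shown to have at least $d_1 \cdots d_n$ members, where $d_i$ is the length of a shortest chain between the $i$th pair of opposite faces. When the length and volume bounds on a space make this inequality sharp, a conformal elevator spreads the resulting estimates to all locations and scales. This identifies the metric as a snowflake of one defined by chains.

We follow the same plan, with random apartments in place of cubes and the non-integer exponent $Q$ in place of $n$. It shows that a self-similar optimal metric on $\bdry G$ is unique up to bi-Lipschitz equivalence. The new feature is that this metric arises from a $G$-invariant ``distance'' that is \textit{not symmetric}: a certain closed geodesic has different lengths in its two directions. No visual metric can behave in this way.

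Several other ingredients have precedents. Weighting galleries by thickness and building a measure from apartments are ideas of Bourdon \cite{Bou97} and Bourdon--Pajot \cite{BP99}, and bounding conformal dimension by averaging over curves is due to Pansu \cite{Pan89}. Metrics have been constructed from admissible weights by Carrasco Piaggio \cite{Car13}, by Anttila, Eriksson-Bique, and Rainio \cite{AER26} on Laakso-type spaces, and by Nekrashevych \cite{Nek26} on limit spaces of self-similar groups. Lemma \ref{zoom} is a form of the familiar rigidity of Patterson--Sullivan measure classes \cite{Fur02, BHM11}.

Section \ref{definitions} fixes terminology and describes the conformal elevator that we need. In Section \ref{building} we define the group and the non-symmetric weight, and in Section \ref{metric} we turn the weight into the metric $d_{new}$. Section \ref{desnowflake} contains the length-volume inequality and the de-snowflaking argument. Theorems \ref{mainthm} and \ref{entropy} are then proved in Sections \ref{proofmain} and \ref{coarse}.

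\section{Definitions and Notation} \label{definitions}

We write $A \lesssim B$ if $A \leq CB$ for a constant $C$ that does not depend on the points, scales, or group elements involved, and $A \approx B$ if also $B \lesssim A$. In a statement containing an auxiliary radius $R$, the constant may depend on $R$. We use the Morse lemma and approximation by trees without comment; see \cite{GH90}.

A compact metric space $(Z,d)$ is \textit{Ahlfors $q$-regular} if it has a Borel measure $\nu$ with $\nu(B(\xi,r)) \approx r^q$ for $0<r\leq \diam Z$. Such a measure is comparable to Hausdorff $q$-measure. A \textit{$\delta$-path of length $l$} is a sequence $\xi_0,\ldots,\xi_l$ with $d(\xi_{j-1},\xi_j) \leq \delta$. As in \cite{Kin15}, for $0<\e\leq 1$ we consider the discrete length property
\begin{equation} \label{length}
l \gtrsim \left( d(\xi_0,\xi_l)/\delta \right)^{1/\e} \quad \text{for every } \delta\text{-path } \xi_0,\ldots,\xi_l .
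\end{equation}
When $\e=1$, this is automatic. An action on $(Z,d)$ is \textit{strongly quasi-M\"obius} if all group elements change the cross-ratio
$$\chi(\xi,\xi',\eta,\eta') = \frac{d(\xi,\xi')\,d(\eta,\eta')}{d(\xi,\eta)\,d(\xi',\eta')}$$
of distinct points by at most a fixed multiplicative constant.

Suppose that a non-elementary hyperbolic group $G$ acts geometrically on a proper geodesic space $Y$. A metric $d$ on $\bdry Y = \bdry G$ is \textit{visual of parameter $\e$} if $d(\xi,\eta) \approx e^{-\e(\xi,\eta)_y}$, where $(\cdot,\cdot)_y$ is the Gromov product at some $y \in Y$. Such metrics exist for all small $\e$. They are Ahlfors regular of dimension $e(G)/\e$, with respect to the Patterson--Sullivan measure \cite{Coo93}, and they make the action strongly quasi-M\"obius \cite[Lemma 6.9]{Kin15}.

\subsection{Shadows}

Let $G$ act geometrically on a locally finite graph $\cG$ with boundary $Z$ and base vertex $o$. Write $|a-b|$ for the graph distance, $|a| = |o-a|$, and $|g| = |go|$. We assume, as will be the case in our example, that each vertex lies on a geodesic ray from $o$. A \textit{center} of three points of $\cG \cup Z$ is a vertex within a fixed distance of all three sides of a geodesic triangle on these points. For a fixed, sufficiently large $R_0$, the \textit{shadow} of a vertex $c$ is
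$$\Sh(c) = \{ \xi \in Z : (\xi,c)_o \geq |c| - R_0 \}.$$
Given a metric $d$ in the gauge, let $r_d(c) = \diam_d \Sh(c)$. We will use three standard facts.
\begin{enumerate}
\item[(S1)] If $c$ is within $R$ of a center of $o,\xi,\eta$, then $d(\xi,\eta) \approx r_d(c)$. For a suitable $R$, every $c$ admits such a pair $\xi,\eta$.
\item[(S2)] If $c,c'$ are adjacent, then $r_d(c) \approx r_d(c')$. There is $\beta<1$ such that $r_d(c') \lesssim \beta^{|c-c'|} r_d(c)$ whenever $c$ lies on a geodesic from $o$ to $c'$.
\item[(S3)] If $c$ lies on a ray from $o$ to $\xi$, then $B(\xi, r_d(c)/C) \subset \Sh(c)$.
\end{enumerate}
For a visual metric of $\cG$ these hold because $r_d(c) \approx e^{-\e|c|}$. They pass to the rest of the gauge because $Z$ is uniformly perfect, so that quasisymmetries have power-type distortion \cite[Theorem 11.3]{Hei01}.

Let $M$ bound the ratio $r_d(c)/r_d(c')$ for adjacent vertices, and for small $\delta>0$ set
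$$\cS_\delta = \{ c : \delta/M < r_d(c) \leq \delta \}.$$
Every ray from $o$ meets $\cS_\delta$, and by (S2) it does so along a stretch of bounded length. The shadows of the vertices in $\cS_\delta$ therefore cover $Z$ with uniformly bounded multiplicity. If $d$ is $q$-regular with measure $\nu$, then
\begin{equation} \label{count}
\nu(\Sh(c)) \approx r_d(c)^q \qquad \text{and} \qquad \# \cS_\delta \approx \delta^{-q}.
\end{equation}

\subsection{The conformal elevator}

We abbreviate $r_d(go)$ to $r_d(g)$.

\begin{definition}
A metric $d$ in the gauge is \textit{self-similar} if, for each $R$,
$$r_d(g\gamma) \approx r_d(g)\, r_d(\gamma) \quad \text{whenever } g,\gamma \in G \text{ and } |g\gamma| \geq |g|+|\gamma|-R .$$
\end{definition}

In other words, $g^{-1}$ enlarges $\Sh(go)$ to unit size with bounded distortion. The first half of the next lemma is essentially \cite[Lemma 3.1]{Kin15}. The second half is the constraint that our example will violate.

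\begin{lemma} \label{elevator}
If $d$ is in the gauge and the action of $G$ on $(Z,d)$ is strongly quasi-M\"obius, then $d$ is self-similar and $r_d(\gamma^{-1}) \approx r_d(\gamma)$ for all $\gamma \in G$.
\end{lemma}

\begin{proof}
Suppose that $|g\gamma| \geq |g|+|\gamma|-R$. By (S2), we may assume that $|\gamma|$ is large. As the action is cocompact and non-elementary, there is a geodesic line, from $\eta$ to $\xi$ say, that passes successively within bounded distance of $o$, $go$, and $g\gamma o$. There are also $\eta',\xi' \in Z$ whose projections to this line are within bounded distance of $go$ and $g\gamma o$, respectively. Up to bounded error, the centers formed by a base-point and a pair of boundary points are as follows.
$$\begin{array}{c|cccc}
\text{base-point} & \xi,\xi' & \eta,\eta' & \xi,\eta & \xi',\eta' \\ \hline
o & g\gamma o & o & o & go \\
go & g\gamma o & go & go & go \\
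g\gamma o & g\gamma o & go & g\gamma o & g\gamma o
\end{array}$$
By (S1), the first row gives $\chi(\xi,\xi',\eta,\eta') \approx r_d(g\gamma)/r_d(g)$. The second row shows that the cross-ratio of the images under $g^{-1}$ is $\approx r_d(\gamma)$. The third shows that the cross-ratio of the images under $(g\gamma)^{-1}$ is $\approx r_d(\gamma^{-1})$. By hypothesis, these three cross-ratios are comparable.
\end{proof}

Finally, any two elements can be aligned after a bounded correction. There are a finite set $F \subset G$ and a constant $R_1$ such that
\begin{equation} \label{align}
\text{for all } g,\gamma \in G, \text{ some } f \in F \text{ has } |gf\gamma| \geq |gf| + |\gamma| - R_1 .
\end{equation}
Indeed, $G$ fixes no point of $Z$. So for each pair $(a,b)$ in the compact space $(\cG \cup Z)^2$ there is $f$ for which $(f^{-1}a', b')_o$ is bounded for $(a',b')$ near $(a,b)$. Take a finite subcover, and apply it to the pair $(g^{-1}o, \gamma o)$.

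\section{A Non-reversible Weight} \label{building}

\subsection{The group}

Let $P \subset \Hy^2$ be a regular right-angled hexagon, with sides labelled $v_1,h_3,v_2,h_1,v_3,h_2$ in cyclic order. We call the $v_i$ \textit{vertical} and the $h_i$ \textit{horizontal}. The same letters denote the reflections in these sides, which generate a Coxeter group $W$. Two distinct generators commute precisely when they are $v_i$ and $h_j$ with $i \neq j$. A generator $\tau$ is a \textit{descent} of $w \in W$ if $w\tau$ is shorter than $w$, that is, if the line containing the $\tau$-side of $wP$ separates $wP$ from $P$. The descents of $w$ commute with each other. In particular, there is at most one vertical descent and at most one horizontal descent.

Take $36$ copies $P(\sigma,j,k)$ of $P$, indexed by a \textit{color} $\sigma \in \{A,B\}$, by $j \in \Z/6$, and by $k \in \Z/3$. Glue $P(\sigma,j,k)$ to $P(\sigma',j',k')$, using the identity map of $P$,
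\begin{itemize}
\item along each horizontal side, if $\sigma=\sigma'$ and $j=j'$;
\item along $v_1$, if $k=k'$ and $j \equiv j' \bmod 3$;
\item along $v_2$, if $k=k'$ and $j \equiv j' \bmod 2$;
\item along $v_3$, if $k=k'$, $\sigma=\sigma'=A$, and $j \equiv j' \bmod 2$;
\item along $v_3$, if $k=k'$ and $\sigma=\sigma'=B$.
\end{itemize}
The result is a connected complex $K$. Let $G = \pi_1(K)$, and let $X$ be the universal cover of $K$. The hexagons of $X$ are called \textit{chambers}, and they inherit colors and labels. The chambers containing a given edge form a \textit{panel}, and the panels are of the following kinds:
$$\begin{array}{ll}
\text{label } h_i: & \text{three chambers of the same color;}\\
\text{label } v_1: & \text{two chambers of each color;}\\
\text{label } v_2: & \text{three chambers of each color;}\\
\text{label } v_3: & \text{three chambers of color } A, \text{ or six of color } B.
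\end{array}$$

Each vertex link is a complete bipartite graph $K_{3,m}$ with $m \in \{3,4,6\}$. Hence $X$ is $\CAT(-1)$, and $G$ is torsion-free and hyperbolic. Moreover, a simply connected complex of right-angled hyperbolic hexagons whose links are complete bipartite graphs, with both parts of size at least two, is a hyperbolic building \cite{GP01}. Thus $X$ is a building of type $W$.

From now on, $\cG$ is the graph of chambers, two distinct chambers being adjacent if they share a panel. Its paths are \textit{galleries}, and the word formed by the labels along a gallery is its \textit{type}. The base vertex $o$ is a chamber over $P(A,0,0)$, and $Z = \bdry \cG = \bdry G$. Let $\omega(a,b) \in W$ denote the Weyl distance. We need the following properties of buildings \cite[Chapter 5]{AB08}.
\begin{enumerate}
\item[(B1)] A gallery is geodesic if and only if its type is a reduced word. Each reduced word for $\omega(a,b)$ is the type of exactly one gallery from $a$ to $b$.
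\item[(B2)] Each panel contains a unique chamber closest to a given chamber $a$, called the \textit{gate}. The other chambers of the panel are one step farther from $a$.
\item[(B3)] An \textit{apartment} is a map $\alpha \colon W \to \cG$ with $\omega(\alpha(w),\alpha(w')) = w^{-1}w'$. Any two chambers lie in the image of an apartment, and that image contains all geodesic galleries between them.
\end{enumerate}
An apartment extends to an embedding, also denoted by $\alpha$, of $\Sp^1 = \bdry \Hy^2 = \bdry W$ into $Z$. By (B3) and a diagonal argument, every geodesic line in $\cG$ lies in an apartment. In particular, any two points of $Z$ lie in some $\alpha(\Sp^1)$.

\subsection{The balance equations}

For $1/2 \leq s \leq 1$ and $u \geq 0$, put
$$t = 2^{-1/s}, \quad x = \frac{1}{1+e^{2u}}, \quad y = \frac{1}{1+e^{2su}}, \quad \Phi = 2\cosh u \,(2\cosh su)^{1/s}.$$
A direct computation gives
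\begin{equation} \label{identity}
x(1-y)^{1/s} = (1-x)\,y^{1/s} = 1/\Phi .
\end{equation}
When $u = u_{\sigma,i}$, we write $x_{\sigma,i}$, $y_{\sigma,i}$, and $\Phi_{\sigma,i}$ for these quantities. In the next lemma, condition (i) will say that certain probabilities sum to one, and (ii) and (iii) will say that length is additive on the boundary of each apartment.

\begin{lemma} \label{balance}
There are $s \in (1/2,1)$ and positive numbers $\Lambda_\sigma$ and $u_{\sigma,i}$, for $\sigma \in \{A,B\}$ and $i \in \{1,2,3\}$, such that
\begin{enumerate}
\item[\textup{(i)}] $y_{A,1}+y_{B,1} = \frac12$, \ $y_{A,2}+y_{B,2} = \frac13$, \ $y_{A,3} = \frac13$, \ and $y_{B,3} = \frac16$;
\item[\textup{(ii)}] $\Phi_{A,i}/\Phi_{B,i} = \Lambda_A/\Lambda_B$ for $i=1,2$;
\item[\textup{(iii)}] $x_{\sigma,1}+x_{\sigma,2}+x_{\sigma,3} = (1-2t)/(1-t)$ for $\sigma = A,B$;
\item[\textup{(iv)}] $\dfrac{y_{A,1}(1-y_{A,1})}{y_{B,1}(1-y_{B,1})} \neq \dfrac{y_{A,2}(1-y_{A,2})}{y_{B,2}(1-y_{B,2})}$.
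\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s$ for the moment, and regard $x$ and $\Phi$ as functions of $y \in (0,1/2]$. Then $x(y) = 1/(1+(1/y-1)^{1/s})$ increases from $0$ to $1/2$, while $\Phi$ is strictly decreasing and tends to infinity as $y \to 0$. For $m=2,3$ and $\Lambda>0$, there is therefore a unique $Y_m(\Lambda) \in (0,1/m)$ with
$$\Phi(Y_m(\Lambda)) = \Lambda \cdot \Phi(1/m - Y_m(\Lambda)).$$
Note that $Y_m(1/\Lambda) = 1/m - Y_m(\Lambda)$. The function $T(\Lambda) = x(Y_2(\Lambda)) + x(Y_3(\Lambda))$ decreases strictly from $1/2 + x(1/3)$ to $0$. Consequently, there is a unique $\Lambda = \Lambda(s) > 1$ with
$$T(\Lambda) + x(1/3) = T(1/\Lambda) + x(1/6).$$
All of these functions are jointly continuous in $s$ and their argument, so by strict monotonicity $\Lambda(s)$ is continuous. The common value $V(s)$ of the two sides is continuous too, and
$$0 < V(s) \leq T(1) + x(1/3) = x(1/4)+x(1/6)+x(1/3).$$
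At $s=1/2$, the upper bound is $\frac1{10}+\frac1{26}+\frac15$, which is less than $(1-2t)/(1-t) = \frac23$. At $s=1$, we have $(1-2t)/(1-t) = 0$. Thus $V(s) = (1-2t)/(1-t)$ for some $s \in (1/2,1)$. For this $s$, set $\Lambda_A = \Lambda(s)$, $\Lambda_B = 1$, $y_{A,1} = Y_2(\Lambda_A)$, and $y_{A,2} = Y_3(\Lambda_A)$, and let (i) determine the remaining values. Then (i)--(iii) hold. As $\Lambda_A>1$, we also have $u_{A,i} > u_{B,i}$ for $i=1,2$.

Suppose that (iv) fails. Since $y(1-y) = (2\cosh su)^{-2}$, the difference
$$\log\cosh su_{A,i} - \log\cosh su_{B,i}$$
is the same for $i=1$ and $i=2$. By (ii), so is the positive number $\log\cosh u_{A,i} - \log\cosh u_{B,i}$. Now the curve $u \mapsto (\log\cosh u, \log\cosh su)$ is the graph of a strictly convex function. Indeed, its slope $s\tanh(su)/\tanh u$ has logarithmic derivative
$$\frac{2s}{\sinh 2su} - \frac{2}{\sinh 2u} > 0,$$
because $s<1$. Two chords of such a graph with the same non-zero horizontal increment and the same vertical increment must coincide. Hence $u_{\sigma,1} = u_{\sigma,2}$ for both colors, which contradicts (i).
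\end{proof}

We fix these numbers for the rest of the paper and set $Q = 1+s$. A chamber used as a subscript stands for its color.

\subsection{The weight}

For adjacent chambers $a$ and $b$, define
$$p(a,b) = \begin{cases} 1/2 & \text{if their common panel is horizontal,} \\ y_{b,i}/(1-y_{a,i}) & \text{if their common panel has label } v_i. \end{cases}$$
By Lemma \ref{balance}(i), the numbers $y_{c,i}$ sum to $1$ over each $v_i$-panel. Thus, for each panel containing $a$, the function $p(a,\cdot)$ is a probability distribution on the other chambers of that panel. There are at least two of these, so $0<p(a,b)<1$.

If $a = c_0,\ldots,c_n = b$ is a geodesic gallery, we set
$$\rho(a,b) = \prod_{j=1}^n p(c_{j-1},c_j)^{1/s}.$$
This does not depend on the gallery. Indeed, any two reduced words for $\omega(a,b)$ are related by interchanges of a vertical and a horizontal letter. Horizontal steps preserve color, so opposite steps in the resulting square of chambers have the same value of $p$.

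The function $\rho$ is $G$-invariant. A horizontal step has $\rho(a,b)=t$. For a step with label $v_i$, Lemma \ref{balance}(ii) gives $\Lambda_a/\Phi_{a,i} = \Lambda_b/\Phi_{b,i}$, and so \eqref{identity} yields
\begin{equation} \label{step}
\rho(a,b) = \frac{\Lambda_a\, x_{a,i}}{\Lambda_b\,(1-x_{b,i})}.
\end{equation}
The following lemma says that $-\log \rho$ behaves like a hyperbolic metric in every respect except symmetry.

\begin{lemma} \label{rho}
For all chambers $a,b,c$, the following hold.
\begin{enumerate}
\item[\textup{(i)}] $e^{-C|a-b|} \leq \rho(a,b) \leq e^{-|a-b|/C}$, and $\rho(a,b)$ changes by a bounded factor when $a$ or $b$ is replaced by an adjacent chamber.
\item[\textup{(ii)}] If $b$ is within $R$ of a geodesic from $a$ to $c$, then $\rho(a,c) \approx \rho(a,b)\rho(b,c)$.
\item[\textup{(iii)}] $\rho(a,c) \gtrsim \rho(a,b)\rho(b,c)$.
\end{enumerate}
Moreover, there is $g_0 \in G$ for which $\rho(o,g_0^n o)/\rho(o,g_0^{-n}o)$ tends to $0$ or to $\infty$.
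\end{lemma}

\begin{proof}
The first assertion in (i) holds because $p$ takes finitely many values in $(0,1)$. For the second, compare the two adjacent chambers with the gate of their panel. Part (ii) follows from (i), since $\rho$ is multiplicative along geodesics. For (iii), let $m$ be a center of $a,b,c$. Then
$$\rho(a,b)\rho(b,c) \lesssim \rho(a,m)\rho(m,c) \approx \rho(a,c).$$

Starting from $o$, cross $v_1$ into the chamber over $P(B,0,0)$, and then cross $v_2$ into the chamber over $P(A,0,0)$. The latter is $g_0o$ for some $g_0 \in G$. Translates of this gallery form a gallery from $o$ to $g_0^no$ of the reduced type $(v_1v_2)^n$. As $\rho(o,g_0^{-n}o) = \rho(g_0^no,o)$, we find that
$$\left( \frac{\rho(o,g_0^no)}{\rho(o,g_0^{-n}o)} \right)^{s} = \left( \frac{y_{B,1}(1-y_{B,1})}{y_{A,1}(1-y_{A,1})} \cdot \frac{y_{A,2}(1-y_{A,2})}{y_{B,2}(1-y_{B,2})} \right)^{n}.$$
Lemma \ref{balance}(iv) completes the proof.
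\end{proof}

\section{The Optimal Metric} \label{metric}

For a chamber $a$ and distinct $\xi,\eta \in Z$, let
$$D_a(\xi,\eta) = \max \{ \rho(a,c) : c \text{ lies on a geodesic from } \xi \text{ to } \eta \},$$
and put $D_a(\xi,\xi)=0$. Let $m$ be a center of $a,\xi,\eta$. For each $c$ on a geodesic from $\xi$ to $\eta$, Lemma \ref{rho} gives $\rho(a,c) \approx \rho(a,m)\rho(m,c)$. Summing a geometric series, we obtain
\begin{equation} \label{Dcenter}
D_a(\xi,\eta) \approx \rho(a,m) \approx \sum_{c} \rho(a,c),
\end{equation}
where the sum is over any one such geodesic. Our goal in this section is the following.

\begin{prop} \label{mainprop}
There is an Ahlfors $Q$-regular metric $d_{new}$ in the gauge with $d_{new} \approx D_o$.
\end{prop}

We will define $d_{new}$ by chains. The difficulty is that a chain might find a shortcut by jumping between apartments. To exclude this, we put a length measure on the boundary of each apartment and show that the resulting arc-length functions fit together into one Lipschitz function on $Z$. The constructions are written for the base chamber $o$, but they apply to any other, with the same constants.

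\subsection{Length on an apartment} \label{apartment}

Let $\cA$ be the set of apartments with $\alpha(1) = o$, and let $z$ be the center of $P$. A \textit{vertical wall} is a line in $\Hy^2$ made of vertical sides of tiles $wP$; all of these sides have the same label. Distinct vertical walls are disjoint and have no common endpoint. They cut $\Hy^2$ into \textit{regions}, which are arranged in a tree. Each region consists of the tiles in one coset of
$$W_h = \langle h_1,h_2,h_3 \rangle \cong \Z/2 * \Z/2 * \Z/2 ,$$
and an apartment sends all tiles in a region to chambers of one color.

For a vertical wall $L$, let $I(L) \subset \Sp^1$ be the open arc that $L$ cuts off on the side away from $P$. The \textit{foot} of $L$ is its point nearest to $z$. Let $w_LP$ be the tile that contains the foot and lies on the same side of $L$ as $P$. The horizontal lines at the two ends of a vertical side are perpendicular to it, so
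\begin{equation} \label{foot}
\begin{gathered}
\text{the wall through the } v_k\text{-side of } wP \text{ has its foot on that side}\\
\text{if and only if neither of the } h_j \text{ with } j \neq k \text{ is a descent of } w.
\end{gathered}
\end{equation}
If $L$ has label $v_i$ and $\alpha \in \cA$, we define
$$\ell_\alpha(L) = \rho(o,a)\,\Lambda_a\, x_{a,i}, \qquad \text{where } a = \alpha(w_L).$$
The \textit{children} of $L$ are the other walls that bound the region just behind $L$.

\begin{lemma} \label{additive}
The sum of $\ell_\alpha$ over the children of $L$ is $\ell_\alpha(L)$. The sum of $\ell_\alpha$ over the walls bounding the region of $P$ is $\Lambda_o$.
\end{lemma}

\begin{proof}
Let $w = w_Lv_i$, $a = \alpha(w_L)$, and $b = \alpha(w)$. By \eqref{foot}, no $h_j$ with $j \neq i$ is a descent of $w$. Neither is $h_i$, which does not commute with the descent $v_i$. So $w$ is the shortest element of $wW_h$, and $\rho(o,\alpha(wh)) = \rho(o,b)\,t^{n}$ when $h \in W_h$ has length $n$. If $h \neq 1$, the horizontal descent of $wh$ is the last letter of $h$.

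Using \eqref{foot} again, we can list the children $L'$ of $L$. For each $k \neq i$, there is one with label $v_k$ and $w_{L'} = w$. For each $h \neq 1$ with last letter $h_k$, there is one with label $v_k$ and $w_{L'} = wh$. There are $2^{n-1}$ elements of $W_h$ of length $n$ with a prescribed last letter, and $t<1/2$. Therefore
$$\sum_{L'} \ell_\alpha(L') = \rho(o,b)\Lambda_b \left( \Big( 1+\frac{t}{1-2t} \Big) \sum_{k=1}^3 x_{b,k} - x_{b,i} \right) = \rho(o,b)\Lambda_b(1-x_{b,i})$$
by Lemma \ref{balance}(iii). As $\rho(o,b) = \rho(o,a)\rho(a,b)$, equation \eqref{step} shows that this is $\ell_\alpha(L)$. For the region of $P$, the computation is the same except that no wall is omitted.
\end{proof}

Lemma \ref{additive} defines a measure on the set of infinite sequences of walls that start in the boundary of the region of $P$ and pass from parent to child. The arcs along such a sequence shrink to a point of $\Sp^1$. Pushing forward, we obtain a Borel measure $\lambda_\alpha$ on $\Sp^1$ with
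$$\lambda_\alpha(\Sp^1) = \Lambda_o \qquad \text{and} \qquad \lambda_\alpha(I(L)) = \ell_\alpha(L).$$
It has no atoms, as $\ell_\alpha \to 0$ along each sequence.

For $w \in W$ and $R>0$, let $O_R(w)$ be the set of $\theta \in \Sp^1$ for which the ray from $z$ to $\theta$ meets the open ball $B(wz,R)$. This is an open arc or the whole circle. Since $w$ has at most one horizontal descent, \eqref{foot} provides a vertical wall $L(w)$ whose foot lies on a side of $wP$. A ray from $z$ that meets a wall, or is asymptotic to it, passes within a universal distance of its foot. Thus, for a fixed $R_2$,
\begin{equation} \label{lowerarc}
\overline{I(L(w))} \subset O_{R_2}(w) \qquad \text{and} \qquad \lambda_\alpha(I(L(w))) \approx \rho(o,\alpha(w)).
\end{equation}
It follows that $\lambda_\alpha$ has full support. We take the constant $R_0$ in the definition of shadows so large that $\alpha(O_{R_2}(w)) \subset \Sh(\alpha(w))$ for all $\alpha$ and $w$.

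\begin{lemma} \label{upperarc}
For each $R$, we have $\lambda_\alpha(O_R(w)) \lesssim \rho(o,\alpha(w))$.
\end{lemma}

\begin{proof}
Let $\ell'$ and $\lambda'$ be defined like $\ell_\alpha$ and $\lambda_\alpha$, but with base tile $wP$ and base chamber $\alpha(w)$. Up to a $\lambda_\alpha$-null set, the open set $O_R(w)$ is a disjoint union of arcs $I(L)$ with $\dist(z,L) > \dist(z,wz)+R$. Such a wall $L$ does not separate $z$ from $wz$, so it cuts off the same arc for both base tiles.

The ray from $z$ through the foot of $L$ ends in $I(L)$. It therefore meets $B(wz,R)$, and it does so before reaching $L$. Projection to $L$ is $1$-Lipschitz, so the projections of $z$ and $wz$ are within $R$ of each other. Also, $w$ lies within bounded distance of a geodesic in $W$ from $1$ to $w_L$. Lemma \ref{rho} now gives $\ell_\alpha(L) \approx \rho(o,\alpha(w))\,\ell'(L)$. The sum of $\ell'(L)$ over our disjoint arcs is at most $\lambda'(\Sp^1) = \Lambda_{\alpha(w)}$.
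\end{proof}

For each $w$, choose an endpoint $\theta(w)$ of $L(w)$. Let $\theta_0 = \theta(1)$, and let $[\theta_0,\theta]$ denote the counterclockwise arc.

\begin{lemma} \label{potential}
There is a map $\varphi_o \colon Z \to \R/\Lambda_o\Z$ such that
$$\varphi_o(\alpha(\theta)) = \lambda_\alpha([\theta_0,\theta]) \qquad \text{and} \qquad \dist(\varphi_o(\xi),\varphi_o(\eta)) \lesssim D_o(\xi,\eta)$$
for all $\alpha \in \cA$, $\theta \in \Sp^1$, and $\xi,\eta \in Z$. In particular, $\varphi_o$ is injective on each $\alpha(\Sp^1)$.
\end{lemma}

\begin{proof}
Given a chamber $c$, let $w = \omega(o,c)$, choose $\alpha \in \cA$ with $\alpha(w)=c$, and set
$$U(c) = \lambda_\alpha([\theta_0,\theta(w)]) \in \R/\Lambda_o\Z .$$
We claim that this does not depend on $\alpha$. Let $\Omega$ be the union of the regions met by a geodesic gallery from $P$ to $wP$. By (B1), all choices of $\alpha$ agree on this gallery, so they give the same colors to the regions in $\Omega$. A geodesic gallery from $P$ to any tile of $\Omega$ stays in $\Omega$, and its weight depends only on labels and colors. Hence $\ell_\alpha(L)$ is independent of $\alpha$ for each wall $L$ in the frontier of $\Omega$. The corresponding arcs $I(L)$ are disjoint and, by Lemma \ref{additive}, carry all of $\lambda_\alpha$. None of them contains $\theta_0$ or $\theta(w)$, so each is either contained in $[\theta_0,\theta(w)]$ or disjoint from it. This proves the claim.

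Now suppose that $c$ and $c'$ are adjacent and $|c'| = |c|+1$. By (B3), we can write $c=\alpha(w)$ and $c'=\alpha(w')$ with the same $\alpha \in \cA$. Both $\theta(w)$ and $\theta(w')$ lie in the connected set $O_R(w)$ for a fixed $R$, so Lemma \ref{upperarc} gives
\begin{equation} \label{Ulip}
\dist(U(c),U(c')) \lesssim \rho(o,c).
\end{equation}
Passing through the gate of the common panel, we see that \eqref{Ulip} holds for all adjacent chambers.

Consequently, $U$ converges along each geodesic ray. Asymptotic rays stay a bounded distance apart, so the limit depends only on the endpoint $\xi$; call it $\varphi_o(\xi)$. Summing \eqref{Ulip} along a geodesic from $\xi$ to $\eta$ and using \eqref{Dcenter} gives the Lipschitz bound. If $w_n$ is a geodesic ray in $W$ with endpoint $\theta$, then $\theta(w_n) \to \theta$. As $\lambda_\alpha$ has no atoms, the formula for $\varphi_o(\alpha(\theta))$ follows. Injectivity holds because $\lambda_\alpha$ has full support.
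\end{proof}

\subsection{The definition of $d_{new}$}

For each chamber $a$, let
$$d_a(\xi,\eta) = \inf \Big\{ \sum_{j=1}^l D_a(\xi_{j-1},\xi_j) : \xi = \xi_0,\ldots,\xi_l = \eta \Big\},$$
and set $d_{new} = d_o$. Each $d_a$ is a pseudometric with $d_a \leq D_a$, and so it is continuous on $Z \times Z$. By Lemma \ref{rho}(iii), we have $D_a \gtrsim \rho(a,b)D_b$, and therefore
\begin{equation} \label{basechange}
d_a \gtrsim \rho(a,b)\, d_b
\end{equation}
for all chambers $a$ and $b$.

Let $\xi \neq \eta$. Choose an apartment $\alpha$ with $\xi,\eta \in \alpha(\Sp^1)$, and let $b = \alpha(1)$. Lemma \ref{potential}, applied with base chamber $b$, shows that
$$d_b(\xi,\eta) \gtrsim \dist(\varphi_b(\xi),\varphi_b(\eta)) > 0.$$
By \eqref{basechange}, then, $d_a(\xi,\eta)>0$ for every $a$.

We now use the group to make this uniform. The pairs of endpoints of geodesic lines through a chamber $b$ form a compact set disjoint from the diagonal, so $d_b$ has a positive lower bound on it. There are finitely many $G$-orbits of chambers, so the bound can be taken independent of $b$. Given $\xi \neq \eta$, choose $b$ on a geodesic between them with $\rho(o,b) = D_o(\xi,\eta)$. Then \eqref{basechange} gives
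$$D_o(\xi,\eta) \geq d_{new}(\xi,\eta) \gtrsim \rho(o,b)\,d_b(\xi,\eta) \gtrsim D_o(\xi,\eta).$$

Next, let $\xi,\eta,\zeta$ be distinct, and put $k = (\xi,\eta)_o - (\xi,\zeta)_o$. The centers of $o,\xi,\eta$ and of $o,\xi,\zeta$ lie near a ray from $o$ to $\xi$, at signed distance $k+O(1)$ from each other. By \eqref{Dcenter} and Lemma \ref{rho},
$$\frac{d_{new}(\xi,\eta)}{d_{new}(\xi,\zeta)} \lesssim \max\{ e^{-k/C}, e^{-Ck} \}.$$
Thus $d_{new}$ is quasisymmetrically equivalent to the visual metrics of $\cG$. By (S1) and \eqref{Dcenter}, we also have
\begin{equation} \label{rnew}
r_{d_{new}}(c) \approx \rho(o,c).
\end{equation}
In particular, $d_{new}$ is self-similar.

\subsection{Random apartments}

It remains to find the measure.

\begin{lemma} \label{random}
There is a probability measure $\Pb$ on $\cA$ such that, for every chamber $c$,
$$\Pb\big( c \in \alpha(W) \big) = \rho(o,c)^s .$$
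\end{lemma}

\begin{proof}
Put $\alpha(1)=o$, and define $\alpha(w)$ by induction on the length of $w$. If $w$ has a single descent $\tau$, choose $\alpha(w)$ among the other chambers in the $\tau$-panel of $\alpha(w\tau)$. We do this according to the distribution $p(\alpha(w\tau),\cdot)$, with a fresh random choice. If $w$ has two descents $\tau$ and $\tau'$, they commute. As the links are complete bipartite, exactly one chamber completes the square on $\alpha(w\tau\tau')$, $\alpha(w\tau)$, and $\alpha(w\tau')$, and we take it to be $\alpha(w)$. The resulting map sends galleries to galleries of the same type, so it is an apartment by (B1).

Let $w = \omega(o,c)$, and let $[1,w]$ be the set of elements on geodesics from $1$ to $w$. By (B1), all apartments in $\cA$ that contain $c$ have the same restriction $\alpha_c$ to $[1,w]$. Our random apartment contains $c$ exactly when its choices in $[1,w]$ are those of $\alpha_c$. This has probability
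$$\pi(c) = \prod p\big(\alpha_c(w'\tau),\alpha_c(w')\big),$$
where the product runs over the $w' \in [1,w]$ having a single descent $\tau$.

We show by induction that $\pi(c) = \rho(o,c)^s$. If $w$ has a single descent $\tau$, then $[1,w] = [1,w\tau] \cup \{w\}$. Hence $\pi(c) = \pi(c_1)p(c_1,c)$ with $c_1 = \alpha_c(w\tau)$, as required. If $w$ has a second descent $\tau'$, then $[1,w] \setminus \{w\} = [1,w\tau] \cup [1,w\tau']$. These two sets intersect in $[1,w\tau\tau']$, because the weak order has meets \cite[Theorem 3.2.1]{BB05}. With $c_2 = \alpha_c(w\tau')$ and $c_0 = \alpha_c(w\tau\tau')$, we get
$$\pi(c) = \frac{\pi(c_1)\pi(c_2)}{\pi(c_0)} = \rho(o,c_1)^s\, p(c_0,c_2) = \rho(o,c_1)^s\, p(c_1,c) = \rho(o,c)^s . \qedhere$$
\end{proof}

Each $\ell_\alpha(L)$ depends on finitely many values of $\alpha$, so we may define a Borel measure on $Z$ by
$$\mu = \int_{\cA} \alpha_*\lambda_\alpha \, d\Pb(\alpha).$$
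We claim that
\begin{equation} \label{mushadow}
\mu(\Sh(c)) \approx \rho(o,c)^{Q}.
\end{equation}
The apartments containing $c$ have probability $\rho(o,c)^s$, and by \eqref{lowerarc} each gives mass $\gtrsim \rho(o,c)$ to $\Sh(c)$. This is the lower bound. Conversely, if $\alpha(\theta) \in \Sh(c)$, then a ray in $\alpha(W)$ from $o$ to $\alpha(\theta)$ contains a chamber $c'$ with $|c-c'| \leq R$, and $\theta \in O_{R'}(\omega(o,c'))$. Here $R$ and $R'$ are fixed. Lemmas \ref{upperarc} and \ref{random} give
$$\mu(\Sh(c)) \lesssim \sum_{|c-c'| \leq R} \rho(o,c')^{s}\rho(o,c') \lesssim \rho(o,c)^Q .$$
By (S2) and (S3), each $d_{new}$-ball lies between two shadows of comparable diameter. So \eqref{rnew} and \eqref{mushadow} show that $(Z,d_{new},\mu)$ is Ahlfors $Q$-regular, and Proposition \ref{mainprop} is proved.

\section{De-snowflaking} \label{desnowflake}

Throughout this section, $d$ is an arbitrary metric in the gauge, and $\cS_\delta$ is defined with respect to $d$. Our aim is the following analog of \cite[Proposition 4.1]{Kin15}.

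\begin{prop} \label{desnow}
Let $0<\e \leq 1$. Suppose that $d$ is self-similar, is Ahlfors regular of dimension $Q/\e$, and has the discrete length property \eqref{length}. Then $r_d(c) \approx \rho(o,c)^\e$ for all chambers $c$. Equivalently, $d \approx d_{new}^{\,\e}$.
\end{prop}

\subsection{A discrete length-volume inequality}

Fix a geodesic line through $1$ in $W$, with endpoints $\theta^\pm$. For each $\alpha \in \cA$, its image is a geodesic line through $o$. Hence there is $\delta_0>0$ such that $d(\alpha(\theta^-),\alpha(\theta^+)) \geq \delta_0$ for all $\alpha \in \cA$. Let $\cL(\delta)$ be the least length of a $\delta$-path whose endpoints are at distance at least $\delta_0$. The next statement takes the place of the inequality for cubes in \cite[Proposition 4.4]{Kin15}.

\begin{prop} \label{lv}
For all small $\delta>0$,
$$\cL(\delta) \lesssim \sum_{c \in \cS_\delta} \mu(\Sh(c))^{1-1/Q} \lesssim (\# \cS_\delta)^{1/Q}.$$
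\end{prop}

\begin{proof}
Let $\alpha \in \cA$. Each point of $\alpha(\Sp^1)$ is the end of a ray from $o$ in $\alpha(W)$, and this ray meets $\cS_\delta$. So the closures of the shadows of the chambers in $\cS_\delta \cap \alpha(W)$ form a finite cover of $\alpha(\Sp^1)$ by closed sets of diameter at most $\delta$. As the circle is connected, a chain of distinct members of this cover joins $\alpha(\theta^-)$ to $\alpha(\theta^+)$. Choosing points in consecutive intersections gives a $\delta$-path, and so
$$\cL(\delta) \leq \#(\cS_\delta \cap \alpha(W)).$$
Integrating with respect to $\Pb$ gives $\cL(\delta) \leq \sum_{c \in \cS_\delta} \rho(o,c)^{Q-1}$. By \eqref{mushadow}, this is the first inequality. The second follows from H\"older's inequality, because the shadows have bounded multiplicity.
\end{proof}

Property \eqref{length} implies that $\cL(\delta) \gtrsim \delta^{-1/\e}$. Comparing with \eqref{count}, we obtain a lower bound on dimension.

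\begin{cor} \label{lower}
If $d$ is Ahlfors $q$-regular and satisfies \eqref{length}, then $q \geq Q/\e$.
\end{cor}

When equality holds, the middle term of Proposition \ref{lv} carries more information.

\begin{lemma} \label{nonsingular}
Suppose that $d$ satisfies \eqref{length} and is Ahlfors $Q/\e$-regular with measure $\nu$. Then $\mu$ and $\nu$ are not mutually singular.
\end{lemma}

\begin{proof}
For $c \in \cS_\delta$, we have $\nu(\Sh(c))^{1/Q} \approx \delta^{1/\e}$. Proposition \ref{lv} therefore gives
\begin{equation} \label{affinity}
\sum_{c \in \cS_\delta} \mu(\Sh(c))^{1-1/Q}\,\nu(\Sh(c))^{1/Q} \gtrsim \delta^{1/\e}\cL(\delta) \gtrsim 1 .
\end{equation}
Suppose that the measures are singular, and let $\kappa>0$. There are disjoint compact sets $E$ and $E'$ with $\mu(Z \setminus E)<\kappa$ and $\nu(Z\setminus E')<\kappa$. If $\delta < \dist(E,E')$, then each shadow in \eqref{affinity} misses $E$ or misses $E'$. Split the sum accordingly. By H\"older's inequality and bounded multiplicity, it is $\lesssim \kappa^{1-1/Q} + \kappa^{1/Q}$. This contradicts \eqref{affinity} when $\kappa$ is small.
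\end{proof}

\subsection{Proof of Proposition \ref{desnow}}

We now use the conformal elevator to convert information at a single density point into a bound at every location and scale.

\begin{lemma} \label{zoom}
Suppose that $d$ is self-similar and Ahlfors $q$-regular with measure $\nu$. If $\mu$ and $\nu$ are not mutually singular, then $r_d(c)^q \approx \rho(o,c)^Q$ for all chambers $c$.
\end{lemma}

\begin{proof}
For $g \in G$, let
$$J(g) = \frac{\nu(\Sh(go))}{\mu(\Sh(go))} \approx \frac{r_d(g)^q}{\rho(o,go)^Q}.$$
By cocompactness, it is enough to show that $J \approx 1$. Self-similarity and Lemma \ref{rho}(ii) give
\begin{equation} \label{J}
J(g\gamma) \approx J(g)J(\gamma) \quad \text{whenever } |g\gamma| \geq |g|+|\gamma|-R_1 .
\end{equation}

The measure $\mu$ is doubling for $d_{new}$. Thus, $\mu$-almost every point is both a Lebesgue point for the density of $\nu$ and a point where the singular part of $\nu$ has derivative zero \cite[Section 3.4]{HKST15}. The density is positive on a set of positive measure, so there are $\xi \in Z$ and $0<\kappa<\infty$ with
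\begin{equation} \label{lebesgue}
\lim_{r \to 0} \frac{|\nu - \kappa\mu|(B(\xi,r))}{\mu(B(\xi,r))} = 0 .
\end{equation}
Here $|\cdot|$ denotes total variation, and balls are taken in $d_{new}$.

Let $c_0,c_1,\ldots$ be a ray from $o$ to $\xi$, and fix $\gamma \in G$. By cocompactness and \eqref{align}, there are $g_n \in G$ with $|g_no - c_n|$ uniformly bounded and $|g_n\gamma| \geq |g_n|+|\gamma|-R_1$. Every point of $\Sh(g_no) \cup \Sh(g_n\gamma o)$ has Gromov product at least $n-C$ with $\xi$. Both shadows therefore lie in a ball $B_n = B(\xi,C'\rho(o,c_n))$. By \eqref{mushadow} and Lemma \ref{rho}(ii), each has $\mu$-measure $\gtrsim \rho(o,\gamma o)^Q\mu(B_n)$. As $\gamma$ is fixed, \eqref{lebesgue} implies that
$$J(g_n) \to \kappa \qquad \text{and} \qquad J(g_n\gamma) \to \kappa .$$
Letting $n \to \infty$ in \eqref{J}, we conclude that $J(\gamma) \approx 1$. The constant is that of \eqref{J}, so it does not depend on $\gamma$.
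\end{proof}

Under the hypotheses of Proposition \ref{desnow}, Lemma \ref{nonsingular} allows us to apply Lemma \ref{zoom} with $q=Q/\e$. This gives $r_d(c) \approx \rho(o,c)^\e$. By (S1) and \eqref{rnew}, that estimate is equivalent to $d \approx d_{new}^{\,\e}$, and the proposition follows.

\section{Proof of Theorem \ref{mainthm}} \label{proofmain}

Let $G = \pi_1(K)$ and $Q = 1+s$ be as in Section \ref{building}, so that $3/2<Q<2$. Every metric satisfies \eqref{length} with $\e=1$. By Corollary \ref{lower}, every Ahlfors regular metric in the gauge therefore has dimension at least $Q$. Proposition \ref{mainprop} provides one of dimension exactly $Q$, which proves (i).

The remaining parts rest on one observation. If $d$ is in the gauge and $G$ acts on $(Z,d)$ in a strongly quasi-M\"obius way, then
\begin{equation} \label{never}
\text{there is no } \beta>0 \text{ with } r_d(c) \approx \rho(o,c)^\beta \text{ for all } c .
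\end{equation}
Indeed, Lemma \ref{elevator} would otherwise give $\rho(o,g_0^no) \approx \rho(o,g_0^{-n}o)$, contrary to Lemma \ref{rho}.

Suppose that such a metric $d$ is optimal. It is self-similar by Lemma \ref{elevator}, so Proposition \ref{desnow} applies with $\e=1$ and contradicts \eqref{never}. This is the first assertion of (ii). A visual metric is Ahlfors regular, lies in the gauge, and makes the action strongly quasi-M\"obius. Its dimension is thus at least $Q$ and cannot equal $Q$, which is the second assertion.

Finally, let $\nu$ be the Patterson--Sullivan measure of a geometric action, and let $d$ be a visual metric for this action. If $\mu$ and $\nu$ were not mutually singular, then Lemma \ref{zoom} would contradict \eqref{never}. As $\mu$ is comparable to the Hausdorff $Q$-measure of $d_{new}$, this proves (iii). \qed

\begin{remark}
Passing to a subgroup of finite index does not restore Conjecture \ref{conj}(b). Such a subgroup still acts cocompactly on $X$ and contains a power of $g_0$, and nothing else about $G$ was used.
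\end{remark}

\begin{remark}
The inequality $s \neq 1$ was essential in Lemma \ref{balance}(iv), since for $s=1$ the curve in that proof is a straight line. One can read the balance equations as series and parallel laws for a network with $Q$-energy. For $Q=2$ the network is linear and its transition probabilities are reversible. The example exploits the loss of this reciprocity when $Q \neq 2$.
\end{remark}

\section{Entropy in Coarse Geometry} \label{coarse}

A metric space $Y$ is $\AC_u(-1)$ if there are $y \in Y$ and $C \geq 0$ such that
\begin{equation} \label{acu}
(y_0,y_l)_y \geq \min_{1 \leq j \leq l} (y_{j-1},y_j)_y - \log l - C
\end{equation}
for all chains $y_0,\ldots,y_l$ in $Y$. Every $\CAT(-1)$-space has this property \cite{BF06}. An $\AC_u(-1)$-space is not guaranteed to carry a visual metric of parameter $1$, so Theorem \ref{entropy} does not follow formally from Theorem \ref{mainthm}. This is why we allowed $\e<1$ in Section \ref{desnowflake}.

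\begin{proof}[Proof of Theorem \ref{entropy}]
Let $G$ act geometrically on a proper, geodesic $\AC_u(-1)$-space $Y$. Choose a visual metric $d$ on $\bdry Y = Z$ of some parameter $0<\e \leq 1$. It is Ahlfors regular of dimension $e(G)/\e$, and the action on it is strongly quasi-M\"obius.

We obtain \eqref{length} as in \cite[Section 6.3]{Kin15}. Gromov products on the boundary agree with limits of interior Gromov products up to a fixed additive error. Hence \eqref{acu} holds for chains in $\bdry Y$ after $C$ is increased. For a $\delta$-path $\xi_0,\ldots,\xi_l$, this says that $d(\xi_0,\xi_l) \lesssim l^{\e}\delta$, which is \eqref{length}.

Corollary \ref{lower} now gives $e(G) \geq Q$. If equality held, then Lemma \ref{elevator} and Proposition \ref{desnow} would give $r_d(c) \approx \rho(o,c)^\e$, contradicting \eqref{never}.
\end{proof}

\begin{remark}
In our example, the conformal dimension is attained by a metric that is visual for the invariant but non-symmetric function $-\log\rho$. We do not know whether Conjecture \ref{conj}(b) becomes true for all hyperbolic groups once non-symmetric distances of this kind are admitted.
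\end{remark}

\end{document}
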